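\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent Proof. \quad}
\newcommand{\epf}{\hfill $\square$\medskip}
\begin{document}

\noindent
{\bf Sampling eigenvalues of the circular $\beta$-ensemble in polylogarithmic time}

\begin{quote}\small
The Killip--Nenciu recurrence samples the circular $\beta$-ensemble of size $N$, but needs order $N$ operations even if only one eigenvalue is wanted. We show that for every $\beta>0$ the $j$th eigenvalue can be computed from a table of independent random numbers in $(\log (N/\varepsilon))^{O(1)}$ operations. The $N$ values so defined have a joint distribution within total variation distance $\varepsilon$ of the true one. This includes the eigenvalues of a Haar distributed unitary matrix. The modulus of the characteristic polynomial of the same sample can be evaluated anywhere on the unit circle, to any fixed relative accuracy, at a similar cost. The proof writes the ensemble as a mixture of gases with exponentially decaying correlations, and shows that the mixing field is a weak perturbation of a Gaussian field on all scales.
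\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The circular $\beta$-ensemble consists of $N$ points $e^{i\theta_1},\dots,e^{i\theta_N}$ with probability density function (p.d.f.) proportional to
\begin{equation}\label{cbe}
\prod_{1\le j<k\le N}|e^{i\theta_k}-e^{i\theta_j}|^\beta .
\end{equation}
For $\beta=2$ these are the eigenvalues of a Haar distributed element of $U(N)$, and $\beta=1,4$ give Dyson's other two circular ensembles.

Forrester and Rains \cite{FR} open their study of unitary Hessenberg matrices with the question of how (\ref{cbe}) is best sampled. The standard answer is due to Killip and Nenciu \cite{KN}, following Dumitriu and Edelman \cite{DE}. The points are the zeros of the polynomial $\chi_N$ generated from $\chi_0=1$ by
\begin{equation}\label{rec}
\chi_{k+1}(\lambda)=\lambda\chi_k(\lambda)-\bar\alpha_k\lambda^k\bar\chi_k(1/\lambda),
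\end{equation}
where the $\alpha_k$ are independent with explicit distributions. In \cite{FR} the underlying Jacobian is computed directly, and a different random recurrence of three terms is found. Later work has dealt with finding the zeros efficiently \cite{FaR}, and with general potentials \cite{GBV}. For tridiagonal models the whole spectrum costs $O(N\log N)$ operations at fixed precision \cite{CR}.

All these methods generate order $N$ random numbers before any eigenvalue is known. Faster methods exist for certain marginals at $\beta=2$, where the process is determinantal. One can sample its restriction to a window \cite{HKPV}, and Devroye and Hamdan \cite{DH} sample one uniformly chosen eigenvalue of the Gaussian unitary ensemble exactly in expected time $O(N^{2/3})$. These methods do not give access to prescribed eigenvalues of one fixed sample.

Our purpose is to show that such access is possible for every $\beta>0$, at a cost exponentially smaller than that of (\ref{rec}). We give an algorithm which takes $N$, $\varepsilon$ and an index $j$, consults a table of independent uniform random numbers, and returns an angle $\tilde\theta_j$ after at most
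\begin{equation}\label{cost}
C_\beta\,\big(\log (N/\varepsilon)\big)^{O(1)}
\end{equation}
operations. There is no preprocessing, and nothing is remembered between calls. The whole vector $(\tilde\theta_1,\dots,\tilde\theta_N)$ is within total variation distance $\varepsilon$ of an ordered sample from (\ref{cbe}). This is Theorem \ref{main} below, and Theorem \ref{char} is the companion result for $|\chi_N|$. The exponent in (\ref{cost}) is an absolute constant. It is large, and we do not claim that the algorithm is practical.

Local access to huge random objects was introduced in \cite{GGN}; see also \cite{BRY}. It is known for Gibbs measures with short range interactions and rapid spatial mixing \cite{AJ,FGWWY,LWY}. The gas (\ref{cbe}) has neither property. Its interaction is logarithmic, and the displacements of its points are correlated on all scales up to $N$.

In Section 2 we introduce an auxiliary field, conditional on which the long range interaction is replaced by a weak harmonic confinement of each point. This is a Gaussian covariance decomposition of the kind used in the renormalization group (compare \cite{BB}), and the confinement recalls the local relaxation measure of \cite{ESY}. In Section 3 we show that the conditioned gas forgets boundary conditions exponentially fast, and so can be sampled locally. The main estimate is in Section 4. There we show that the non-Gaussian part of the force on each mode of the field is small, and can be estimated by looking at one short arc chosen at random. In Section 5 this allows the field to be sampled by running a Markov chain backwards, and the theorems follow.

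\section{A decomposition of the circular $\beta$-ensemble}

\subsection{Preliminaries}

A \emph{step} is an arithmetic operation, a comparison or an evaluation of an elementary function on real numbers, or the reading of one entry of the random table. Every random choice below has its own addresses in the table, so it comes out the same whenever it is repeated.

Fix $\beta>0$ and put $\kappa=\pi\beta$. Constants $C,c>0$ depend only on $\beta$. Given $N$ and $0<\varepsilon<1/2$, let $\Lambda=\max(\lceil\log(N/\varepsilon)\rceil,\Lambda_0)$, where $\Lambda_0$ is a large integer depending on $\beta$. No number larger than $\exp(\Lambda^{O(1)})$ will be formed. Until Section 5.2 we assume $N\ge\Lambda^{40}$, and we set
$$
M=\lfloor N/\Lambda^{30}\rfloor,\qquad K=N/M\in[\Lambda^{30},2\Lambda^{30}],\qquad m=\lceil K\Lambda^2\rceil,\qquad T=\Lambda^3 .
$$
A quantity is \emph{negligible} if it is bounded by $Ce^{-c\Lambda^2}$. It remains so when multiplied by $e^{C\Lambda}$, and in particular by fixed powers of $N$. We write $a\approx b$ if $a-b$ is negligible. An event holds \emph{with high probability} if its complement has negligible probability, and two laws are \emph{close} if their total variation distance is negligible.

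We scale the circle to $\mathbb R/N\mathbb Z$, with distance $d$, and put $\ip fg=\int_0^Nfg\,dx$. A function of $k\in(2\pi/N)\mathbb Z$ acts on periodic functions as a Fourier multiplier. By \emph{the strip} we mean $|{\rm Im}\,z|\le K/2$. Suppose a function is analytic and bounded by $\Lambda^{O(1)}$ in the strip. On an interval of length $O(m)$ its Chebyshev interpolant of degree $\Lambda^5$ then approximates it, with any fixed number of derivatives, up to a negligible error. This remains true if the interpolated values have negligible errors. All derivatives and integrals needed by the algorithm are computed in this way.

A configuration is an increasing sequence $x_j=j+u_j$ $(j\in\mathbb Z)$ with $u_{j+N}=u_j$. Let $\Omega\subset\mathbb R^N$ be the set of such $u$. It is convex, and closed under coordinatewise maximum and minimum. Define the periodic function
$$
\eta(x)=x-j-\tfrac12\qquad(x_j\le x<x_{j+1}),
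$$
and write $\eta_0$ for the case $u=0$. Each $\eta(x)$ is increasing in $u$, and $|\eta|\le\max|u_j|+\frac12$. With $\bar u$ the mean of the $u_j$, direct calculation gives
\begin{equation}\label{eta}
\eta'=1-\sum_j\delta_{x_j},\quad \ip1\eta=N\bar u,\quad \ip\eta\eta=\sum_{j=1}^Nu_j^2+\frac N{12},\quad
\ip f\eta=\ip f{\eta_0}+\sum_{j=1}^N\int_j^{x_j}f .
\end{equation}

Next put
$$
v(x)=-\log(1-e^{-\pi|x|/K}),\qquad \omega(k)=k\coth Kk .
$$
Expanding the logarithm and using the partial fraction expansion of $\coth$ shows that $v$ has Fourier transform $\pi(\omega(k)-1/K)/k^2$. Equivalently,
\begin{equation}\label{om}
\omega f=K^{-1}f-\pi^{-1}v*f'' .
\end{equation}
For a continuous periodic function $h$, the \emph{screened gas} $P_h$ is the law on $\Omega$ with p.d.f.\ proportional to $e^{-H_h}$, where
$$
H_h(u)=\beta\sum_{i=1}^N\sum_{l>i}v(x_l-x_i)+\frac\kappa{2K}\sum_{j=1}^Nu_j^2-\kappa\ip h\eta .
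$$
Its expectation is written $\E_h$.

The auxiliary field will be expanded in wavelets of Meyer type. With $s=|\log_2|t||$ let
$$
g(t)=\cos\frac{\pi/2}{1+e^{1/s-1/(1-s)}}\quad(0<s<1),
$$
extended by $g(\pm1)=1$ and by $0$ elsewhere. Then $\sum_{n\in\mathbb Z}g(2^nt)^2=1$ for $t\ne0$, and $g$ satisfies the Gevrey bounds $|g^{(r)}|\le C^{r+1}r!^2$. Let $L$ run over $N,N/2,N/4,\dots,L_0$, where $K/\Lambda^2\le L_0<2K/\Lambda^2$. For an index $a=(L,p)$ with $p\in L\mathbb Z/N\mathbb Z$ put
\begin{equation}\label{psi}
\psi_a(x)=\frac{\sqrt L}N\sum_{k\ne0}\sqrt{S(k)}\,g(Lk)e^{ik(x-p)},\qquad
S(k)=\frac1{\kappa|k|}-\frac1{\kappa\omega(k)}=\frac2{\kappa|k|(1+e^{2K|k|})}.
\end{equation}
We add one further index, with $L=N$, $p=0$ and $\psi_a=1$. There are at most $N$ indices. Summing over $p$ first shows that $\sum_a\psi_a\ip{\psi_a}\cdot$ is a multiplier $\tilde S$, where
\begin{equation}\label{St}
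\tilde S(0)=N,\qquad \tilde S=S\quad(0<|k|\le1/L_0),\qquad 0\le\tilde S\le S\quad(|k|>1/L_0).
\end{equation}

\begin{lemma}\label{wave}
Let $a=(L,p)$ and $L^*=\max(K,L)$. Let $\mu$ be one of the multipliers $1$, $K\omega$, $L|k|$ and $i\,{\rm sgn}(k)e^{-s|k|}$ with $s\ge0$. Then
$$
|(\mu\psi_a)(z)|\le C\exp\Big(-c\sqrt{d({\rm Re}\,z,p)/L}\Big)\qquad(|{\rm Im}\,z|\le L^*/2).
$$
For real $z$ the value can be computed with negligible error in $\Lambda^{O(1)}$ steps.
\end{lemma}

\pf The constant function is trivial. Otherwise Poisson summation gives $(\mu\psi_a)(z)=\sum_n\Phi((z-p+nN)/L)$ with
$$
\Phi(w)=\frac1{2\pi}\int\mu(t/L)\Big(\frac2{\kappa|t|(1+e^{2K|t|/L})}\Big)^{1/2}e^{-t\,{\rm Im}\,w}\;g(t)\,e^{it\,{\rm Re}\,w}\,dt .
$$
The factor preceding $g$ extends analytically to the $\frac18$-neighbourhood of $\pm[\frac12,2]$, and is bounded there by $C$. Indeed for $L\ge K$ each part is bounded, and for $L<K$ the square root is $O(e^{-K|{\rm Re}\,t|/L})$, which outweighs the other two. Its product with $g$ therefore satisfies uniform Gevrey bounds. Integrating by parts about $c|{\rm Re}\,w|^{1/2}$ times gives the decay.

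Thus the value is negligible unless $d(z,p)\le\Lambda^4L$. In that case the period $N$ may be replaced by $\min(N,4\Lambda^4L)$ with negligible error, and (\ref{psi}) then has $O(\Lambda^4)$ terms.
\epf

For a real vector $\xi=(\xi_a)$ put $\phi=\sum_a\xi_a\psi_a$. There are $O(\Lambda)$ scales $L$, so
\begin{equation}\label{hb}
\max|\xi_a|\le T\quad\Longrightarrow\quad|\phi|+K|\omega\phi|\le C\Lambda^4\ \hbox{ in the strip}.
\end{equation}
For such $\xi$, the values of $\omega\phi$ on an interval of length $O(m)$ are determined up to a negligible error by at most $\Lambda^6$ of the $\xi_a$, namely those with $p$ within distance $\Lambda^4L$ of the interval.

\subsection{The joint density}

We give $(\xi,u)$ the joint p.d.f.\ proportional to
\begin{equation}\label{joint}
\exp\Big(-\frac12\sum_a\xi_a^2-\frac\kappa2\ip\phi{\omega\phi}-H_{\omega\phi}(u)\Big).
\end{equation}
The law of $u$ given $\xi$ is $P_{\omega\phi}$. The marginal p.d.f.\ of $\xi$ is proportional to $e^{-|\xi|^2/2+W(\xi)}$, where
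\begin{equation}\label{R}
\partial_aW(\xi)=R_{\omega\phi}(\psi_a),\qquad R_h(f):=\kappa\ip{\omega f}{\E_h\eta}-\kappa\ip fh .
\end{equation}

\begin{prop}\label{mix}
Let $(\xi,u)$ have p.d.f.\ (\ref{joint}), and let $U$ be independent and uniform on $[0,N)$. The law of the set $\{e^{2\pi i(x_j+U)/N}\}$ is close to the circular $\beta$-ensemble. With high probability $\sup|\eta|\le3\Lambda^2$ and $\max|\xi_a|\le T$.
\end{prop}

\pf Write $\phi=\Psi\xi$, so that $\Psi\Psi^*=\tilde S$, and put $A=\kappa\omega/(1+\kappa\omega\tilde S)$. We have $(I+\Psi^*\kappa\omega\Psi)\Psi^*A=\Psi^*\kappa\omega$. Hence, given $u$,
\begin{equation}\label{post}
\xi\ \hbox{ is Gaussian with mean }\ \Psi^*A\eta\ \hbox{ and covariance }\ (I+\Psi^*\kappa\omega\Psi)^{-1}\le I,
\end{equation}
and the marginal p.d.f.\ of $u$ is proportional to $\exp(-H_0(u)+\frac12\ip\eta{(\kappa\omega-A)\eta})$. By (\ref{St}), $A(0)=1/(N+K/\kappa)$ and
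\begin{equation}\label{Ak}
0\le A(k)-\kappa|k|\le\frac{2\kappa|k|}{e^{2K|k|}-1}\,1_{|k|>1/L_0}\qquad(k\ne0).
\end{equation}
For an even multiplier $\mu$, (\ref{eta}) gives
$$
\ip\eta{\mu\eta}=\mu(0)N\bar u^2+\frac1N\sum_{k\ne0}\frac{\mu(k)}{k^2}\Big|\sum_{j=1}^Ne^{ikx_j}\Big|^2 .
$$
Since $K/L_0>\Lambda^2/2$, replacing $A$ by $\kappa|k|$ for $k\neq0$ changes the exponent negligibly, uniformly in $u$. We also use (\ref{eta}) to replace $\sum u_j^2$ by $\ip\eta\eta$. The energy is then, up to a constant, $A(0)N\bar u^2/2$ plus a pair potential with Fourier coefficients
$$
\frac{\kappa(\omega-1/K)}{k^2}+\frac{\kappa}{Kk^2}-\frac{\kappa(\omega-|k|)}{k^2}=\frac{\pi\beta}{|k|}.
$$
These are the coefficients of $-\beta\log|1-e^{2\pi ix/N}|$. So after the replacement the cyclic gaps are distributed as for (\ref{cbe}), and $\bar u$ is an independent centred Gaussian of variance at most $2$. A uniform rotation gives the first claim.

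For each $y$, $\eta(y)-\bar u=\sum_{j=1}^N(\{(y-x_j)/N\}-\frac12)$, where the braces denote the fractional part. After the rotation this is distributed as $\frac1{2\pi}\sum\theta_j$, with $\theta_j\in(-\pi,\pi)$ drawn from (\ref{cbe}). The Morris integral \cite[Ch.~4]{Fo} gives
$$
\E\,e^{t\sum\theta_j}=\prod_{j=0}^{N-1}\frac{\Gamma(1+\beta j/2)^2}{|\Gamma(1+\beta j/2+it)|^2}
=\prod_{j=0}^{N-1}\prod_{r\ge1}\Big(1+\frac{t^2}{(r+\beta j/2)^2}\Big)\le e^{C\Lambda t^2}.
$$
So with high probability $|\eta-\bar u|\le\Lambda^2$ at $N$ equally spaced points, and $|\bar u|\le\Lambda^2$. As $\eta(y)-y$ is non-increasing, $\sup|\eta|\le3\Lambda^2$. Finally $\|A\psi_a\|_1\le C$ by Lemma \ref{wave} and (\ref{Ak}). The means in (\ref{post}) are thus $O(\Lambda^2)$, and the bound on $\xi$ follows.
\epf

\section{Sampling from the screened gas}

\subsection{Comparison inequalities}

Call a real periodic function $h$ \emph{admissible} if it is analytic in the strip with $|h|\le\Lambda^5/K$ there. Then $|h'|\le2\Lambda^5/K^2$ on the real line. The one-body terms of $H_h$ therefore have second derivative $\kappa(1/K-h'(x_j))\ge\kappa/2K$. The pair terms are convex on $\Omega$. The Brascamp--Lieb inequality \cite{BL} and Gaussian concentration for uniformly log-concave laws \cite{Le} give
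\begin{equation}\label{BL}
{\rm Var}_hX\le\frac{2K}\kappa\,\E_h|\nabla X|^2,\qquad \E_0e^{\lambda u_j}\le e^{K\lambda^2/2\kappa}.
\end{equation}
Here $\E_0u_j=0$, because $P_0$ is invariant under $u_j\mapsto u_{j+1}$ and $u_j\mapsto-u_{-j}$.

We also use the Holley and FKG inequalities in the form given in \cite{KR}. If p.d.f.'s $p,q$ on $\mathbb R^n$ satisfy $p(u)q(u')\le p(u\wedge u')q(u\vee u')$, then $p$ is stochastically dominated by $q$. If this holds with $p=q$, then increasing functions are positively correlated.

For a set of labels $\A\subset\mathbb Z/N\mathbb Z$ and $y\in\Omega$, let $P_h^{\A,y}$ be $P_h$ conditioned on $u=y$ on $\A$. Since $v$ is convex on $(0,\infty)$, the criterion shows that $P_h^{\A,y}$ increases with $y$ and with $h$. More generally it increases when the derivatives of the one-body terms are decreased. Call $y$ \emph{moderate} if $|y_j|\le K/10$ for $j\in\A$.

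\begin{lemma}\label{comp}
Let $h$ be admissible and $\lambda,t\ge0$.

\noindent{\rm (a)} $|\E_h\eta(x)|\le2\Lambda^5$, ${\rm Cov}_h(\eta(x),\eta(x'))\ge0$, and $\E_he^{\lambda|u_j|}\le2e^{\lambda\Lambda^5+K\lambda^2/2\kappa}$.

\noindent{\rm (b)} If $y$ is moderate, $P_h^{\A,y}(|u_j|>K/5+t)\le4e^{-\kappa t^2/2K}$.

\noindent{\rm (c)} If $|y-y'|\le t$ on $\A$, then $P_h^{\A,y}$ and $P_h^{\A,y'}$ have a coupling with $\E|u_j-u_j'|\le3t$ for all $j$.
\end{lemma}

\pf The gas in the constant field $s/K$ is $P_0$ translated by $s$. So $P_h$ lies between the translates of $P_0$ by $\pm\Lambda^5$. The function $\E_0\eta$ has period $1$ and mean $0$, and $\E_0\eta(x)-x$ is non-increasing, so $|\E_0\eta|\le1$. With (\ref{BL}) and the FKG inequality this gives (a).

Let $P^+$ be the translate of $P_0$ by $K/5$. By (\ref{BL}), the event that $u\ge y$ on $\A$ has $P^+$-probability at least $\frac12$. On this event the conditional law of $P^+$ given the values on $\A$ dominates $P_h^{\A,y}$. Hence $P_h^{\A,y}(u_j>s)\le2P^+(u_j>s)$. The lower tail is treated in the same way, giving (b).

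By convexity of the one-body terms, $P_h^{\A,y+t}$ is dominated by the translate of $P_h^{\A,y}$ by $t$. So in (c) there is a coupling with $u'\le u+t$. By symmetry $\E u_j\le\E u_j'+t$. Thus $\E|u_j+t-u_j'|\le2t$.
\epf

\subsection{The loop equation and decay of boundary effects}

For a smooth periodic function $f$ put $F(x,x')=(f(x)-f(x'))v'(x-x')$. We have
\begin{equation}\label{F}
F(x,x')=w(x-x')\int_0^1f'(x'+t(x-x'))\,dt,\qquad w(r)=-\frac{\pi|r|/K}{e^{\pi|r|/K}-1},
\end{equation}
and $|w^{(n)}(r)|\le CK^{-n}e^{-3|r|/K}$ for $r\ne0$, $n\le2$. In particular $F$ is Lipschitz, although $v$ is singular. Let
$$
Y_f(u)=\sum_{i=1}^N\Big(\kappa f(x_i)\Big(\frac{u_i}K-h(x_i)\Big)-f'(x_i)+\frac\beta2\sum_{l\ne i}F(x_i,x_l)\Big).
$$
Suppose $f$ vanishes near the particles labelled by $\A$, which is no restriction when $\A$ is empty. For small $t$ the change of variables $x_i\mapsto x_i+tf(x_i)$ preserves the ordering and fixes those particles. Differentiating the normalization integral at $t=0$ gives the loop equation (compare \cite{Jo})
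\begin{equation}\label{loop}
\E\,Y_f=0\quad\hbox{under }P_h^{\A,y}.
\end{equation}
We now choose $f$ so that $Y_f$ is essentially an increasing function.

\begin{prop}\label{decay}
Let $h$ be admissible and $y,y'$ moderate. Then $P_h^{\A,y}$ and $P_h^{\A,y'}$ have a coupling with $\E|u_j-u_j'|\approx0$ for all $j$ such that $d(j,\A)\ge m$.
\end{prop}

\pf By comparing both laws with $P_h^{\A,y\wedge y'}$, we may assume $y\le y'$. Take a coupling with $u\le u'$. Fix $j$ and a small constant $\gamma\in(0,1)$, and let $f_0$ be the periodization of ${\rm sech}(\gamma(x-j)/K)$. Then $|f_0'|\le\gamma f_0/K$ and $|f_0''|\le\gamma^2f_0/K^2$. For $f=f_0$, (\ref{F}) gives
$$
|\partial_xF(x,x')|\le C\gamma K^{-2}f_0(x)e^{-|x-x'|/K}.
$$
On the cube $\max|u_l|\le K$ we have $\sum_le^{-|x_i-x_l|/K}\le CK$. Hence on this cube
\begin{align*}
\frac{\partial Y_{f_0}}{\partial u_i}
&=\kappa f_0(x_i)\Big(\frac1K-h'(x_i)\Big)+\kappa f_0'(x_i)\Big(\frac{u_i}K-h(x_i)\Big)-f_0''(x_i)+\beta\sum_{l\not\equiv i}\partial_xF(x_i,x_l)\\
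&\ge\Big(\frac\kappa2-C\gamma\Big)\frac{f_0(x_i)}K .
\end{align*}
Choose $\gamma$ so that $C\gamma\le\kappa/4$.

Let $f$ be $f_0$ times a smooth cutoff, equal to $1$ for $d(x,j)\le m/4$ and to $0$ for $d(x,j)\ge m/2$. Then $f-f_0$ is negligible in $C^2$, and (\ref{loop}) holds for $f$ under both laws. If $u$ and $u'$ lie in the cube, integrating along the segment between them gives
$$
Y_f(u')-Y_f(u)\ge\frac cK(u_j'-u_j)-Ce^{-c\Lambda^2}.
$$
The left side has mean zero. Since $|Y_f|\le CN^2+C\sum|u_i|$, Lemma \ref{comp}(b) shows that the event that $u$ or $u'$ lies outside the cube contributes negligibly to all the expectations. So $\E(u_j'-u_j)\approx0$.
\epf

\subsection{A local sampler}

We need the following consequence of the results of Lov\'asz and Vempala \cite{LV1,LV2}. Let $V$ be a convex function on a convex subset of $\mathbb R^n$. Suppose the subset lies between the balls of radii $1/r$ and $r$ about a known point, and $V-\inf V\le r$ on the smaller ball. Then the p.d.f.\ proportional to $e^{-V}$ can be sampled to within total variation distance $e^{-\Lambda^2}$, using $(nr\Lambda)^{O(1)}$ steps, membership tests and evaluations of $V$.

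\begin{prop}\label{fine}
For admissible $h$ there is a random $\tilde u\in[-K,K]^N$ which can be coupled with a sample $u$ of $P_h$ so that $\E\max_j|\tilde u_j-u_j|\approx0$. Each $\tilde u_j$ is computed in $\Lambda^{O(1)}$ steps from the random table and from values of $h$ within distance $25m$ of $j$. These values may have negligible errors.
\end{prop}

\pf Suppose $\A$ consists of intervals of at least $m$ labels, separated by blocks of between $3m$ and $19m$ labels, and $y$ is moderate. By Lemma \ref{comp}(b), restricting $P_h^{\A,y}$ to $\max|u_j|\le K$ has a negligible effect. After this, so has dropping the pair terms between labels more than $m$ apart, and replacing $h$ near each block by its interpolating polynomial. The blocks are now independent, and each has an explicit log-concave p.d.f.

Consider the configuration of a block which is equally spaced between its two fixed neighbours. It has gaps at least $\frac12$ and $|u_j|\le K/10$. The ball of radius $\frac18$ about it therefore satisfies the hypotheses above with $r=\Lambda^{O(1)}$. So a law close to $P_h^{\A,y}$ can be sampled block by block, in $\Lambda^{O(1)}$ steps per block. If the data within $m$ labels of a block are not moderate, we return $0$ on that block.

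We do this twice. In the first round $\A$ consists of intervals of $m$ labels separated by blocks of between $9m$ and $19m$ labels, and $y=0$. Call the result $u^{(1)}$. In the second round we condition on the values of $u^{(1)}$ on $\A'=\{j:d(j,\A)>m\}$ and resample the rest. The result is $\tilde u$, and it has the stated locality.

Let $u$ have law $P_h$. By Lemma \ref{comp}(a), $\max|u_j|\le K/20$ with high probability. Conditioning on the values of $u$ on $\A$, Proposition \ref{decay} couples $u$ and $u^{(1)}$ so that with high probability they differ negligibly on $\A'$. Lemma \ref{comp}(c) then couples $\tilde u$, with negligible error, to a sample of $P_h^{\A',u}$. The unconditional law of this sample is $P_h$. The exceptional events contribute negligibly to the expectation by Lemma \ref{comp}(a).
\epf

\section{Calculation of the force on the field}

\subsection{Two consequences of the loop equation}

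By a \emph{bump} at $b\in\mathbb Z/M\mathbb Z$ we mean a real periodic function $f$, analytic in the strip, with $|f(z)|\le e^{-d({\rm Re}\,z,bK)/K}$ there. By Cauchy's estimates and (\ref{om}), on the real line
\begin{equation}\label{bump}
K^n|f^{(n)}(x)|+K|\omega f(x)|\le Ce^{-d(x,bK)/K}\qquad(n\le3).
\end{equation}

\begin{prop}\label{small}
If $h$ is admissible and $f$ is a bump, then $|R_h(f)|\le C\Lambda^{10}/K$.
\end{prop}

\pf We first rewrite $Y_f$ in terms of $\eta$, for any smooth $f$. By (\ref{eta}), $\sum_iq(x_i)=\ip q1+\ip{q'}\eta$ for smooth $q$. Also $(\eta^2/2)'=\eta-\sum u_j\delta_{x_j}$, so
$$
\sum_{i=1}^Nf(x_i)u_i=\ip f\eta+\tfrac12\ip{f'}{\eta^2}.
$$
We have $F(x,x)=-f'(x)$ and $\int_{\mathbb R}F(x,x')\,dx'=-v*f'(x)$. Since $w(r)=-1+\pi|r|/2K+O(r^2)$, as distributions
$$
\partial_x\partial_{x'}F=G(x,x')-\frac\pi Kf'(x)\delta(x-x')
$$
with $G$ bounded. Integrating $F$ against $1-\eta'$ in both variables, and removing the diagonal, gives
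$$
\sum_{i=1}^N\sum_{l\ne i}F(x_i,x_l)=\ip{f''}\eta-2\ip{v*f''}\eta-\frac\pi K\ip{f'}{\eta^2}+\mathcal G,\qquad
\mathcal G=\int_0^N\!\!\int_{\mathbb R}G(x,x')\eta(x)\eta(x')\,dx'dx .
$$
The terms $\ip{f'}{\eta^2}$ cancel in $Y_f$, because $\kappa=\pi\beta$. By (\ref{om}), the loop equation becomes
\begin{equation}\label{id}
R_h(f)=\kappa\ip{(fh)'}{\E_h\eta}+\Big(1-\frac\beta2\Big)\ip{f''}{\E_h\eta}-\frac\beta2\,\E_h\mathcal G .
\end{equation}

Now let $f$ be a bump at $b$. The first two terms are $O(\Lambda^{10}/K)$ by (\ref{bump}) and Lemma \ref{comp}(a). Put $\rho(x)=e^{-d(x,bK)/2K}$. From (\ref{F}) and (\ref{bump}),
$$
|G(x,x')|\le CK^{-3}e^{-2|x-x'|/K}\rho(x)\rho(x').
$$
Since the covariance of $\eta$ is non-negative, it follows that
$$
|\E_h\mathcal G|\le CK^{-3}\big(\ip\rho{|\E_h\eta|}^2+{\rm Var}_h\ip\rho\eta\big).
$$
The first term in the bracket is $O(K^2\Lambda^{10})$. By (\ref{BL}) the second is at most $CK\sum_j\E_h\rho(x_j)^2$. This is $O(K^2)$, by $\rho(x_j)^2\le\rho(j)^2e^{|u_j|/K}$ and Lemma \ref{comp}(a).
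\epf

A mode $\psi_a$ of scale $L$ is made up of about $L/K$ bumps, so Proposition \ref{small} alone is useless for large $L$. We need cancellation between the bumps. It comes from the fact that the total force is negligible.

\begin{prop}\label{cons}
If $h$ is admissible and $\int_0^N\sup_{|t|\le K/2}|h(x+it)|\,dx\le\Lambda^8$, then $R_h(1)\approx0$.
\end{prop}

\pf For $|{\rm Im}\,s|<K/2$ consider the analytic function
$$
Z(s)=\E_he^{\kappa\ip{h(\cdot+s)-h}\eta}=\frac{\E_0e^{\kappa\ip{h(\cdot+s)}\eta}}{\E_0e^{\kappa\ip h\eta}}.
$$
It has period $1$, since under $P_0$ the functions $\eta$ and $\eta(\cdot-1)$ have the same law. If $0\le{\rm Re}\,s\le1$ and $|{\rm Im}\,s|\le\Lambda^2$, Cauchy's formula gives $\|h(\cdot+s)-h\|_1\le C\Lambda^{10}/K$. Lemma \ref{comp}(a) with $\lambda=C\Lambda^{10}/K$ then gives $|Z(s)|\le CN$. So the $n$th Fourier coefficient of $Z$ is at most $CNe^{-2\pi|n|\Lambda^2}$, and $Z'(0)\approx0$. But $Z'(0)=\kappa\ip{h'}{\E_h\eta}$, which equals $R_h(1)$ by (\ref{id}).
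\epf

\subsection{A local estimator}

\begin{lemma}\label{loc}
Let $h,\tilde h$ be admissible and $f$ a bump at $b$.

\noindent{\rm (a)} A random variable $X$ with $|X|\le CK$ and $\E X\approx R_h(f)$ can be computed in $\Lambda^{O(1)}$ steps from values of $f$ and $h$ within distance $30m$ of $bK$. These values may have negligible errors.

\noindent{\rm (b)} If $h\approx\tilde h$ within distance $30m$ of $bK$, then $R_h(f)\approx R_{\tilde h}(f)$.

\noindent{\rm (c)} $R_0(f)\approx0$.
\end{lemma}

\pf The Fourier coefficients of $f$ are $O(Ke^{-K|k|/2})$. So $\omega f$ has negligible inner product with any bounded function of period $1$ and mean $0$. Applied to $\E_0\eta$ this gives (c). Applied to $\eta_0$ it gives, by (\ref{eta}),
$$
R_h(f)\approx\kappa\,\E_h\sum_j\int_j^{j+u_j}\omega f-\kappa\ip fh .
$$
By (\ref{bump}), the sum and the last integral may be restricted to distance $m$ from $bK$. Replacing $u$ by the $\tilde u$ of Proposition \ref{fine} defines $X$. The function $\omega f$ is computed from (\ref{om}), where $v(r)$ for $r>0$ is $-\log r$ plus an analytic function. This proves (a). In (b) the same $X$ serves for $h$ and $\tilde h$.
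\epf

Let $\zeta_b$ be the periodization of $\pi^{-1/2}\int_b^{b+1}e^{-(x/K-t)^2}dt$. Then $\sum_{b\bmod M}\zeta_b=1$, and $|\zeta_b(z)|\le Ce^{-d({\rm Re}\,z,bK)^2/2K^2}$ in the strip. In particular $\zeta_b$ is a bounded multiple of a bump.

Let $h=\omega\phi$ with $\max|\xi_a|\le T$, and put $D=40\Lambda^2$. For integers with $0\le t-s\le5D$ set
$$
h_{s,t}=h\sum_{n=s}^t\zeta_n,\qquad r_{s,t}(n)=R_{h_{s,t}}(\zeta_n),\qquad J_b=\sum_{n=b-3D}^br_{b-2D,b+2D}(n).
$$
By (\ref{hb}), each $h_{s,t}$ satisfies the hypotheses of Proposition \ref{cons}. The next lemma says that the force is the divergence of the local current $J_b$.

\begin{lemma}\label{cur}
We have $R_h(\zeta_b)\approx J_b-J_{b-1}$.
\end{lemma}

\pf By Lemma \ref{loc}(b,c), $r_{s,t}(n)\approx0$ for $n$ outside $[s-D,t+D]$. Proposition \ref{cons} therefore gives $\sum_{n=s-D}^{t+D}r_{s,t}(n)\approx0$. By Lemma \ref{loc}(b), moving an endpoint $s$ or $t$ by one has a negligible effect on $r_{s,t}(n)$ when $n$ is at least $D$ from that endpoint. With $s=b-2D$ and $t=b+2D$ we obtain
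\begin{align*}
J_b&\approx-\sum_{n=b+1}^{t+D}r_{s,t}(n)\approx-\sum_{n=b+1}^{t+D}r_{s-1,t}(n),\\
J_{b-1}&\approx\sum_{n=s-1-D}^{b-1}r_{s-1,t}(n)\approx-\sum_{n=b}^{t+D}r_{s-1,t}(n).
\end{align*}
So $J_b-J_{b-1}\approx r_{s-1,t}(b)$, and $r_{s-1,t}(b)\approx R_h(\zeta_b)$ by Lemma \ref{loc}(b).
\epf

\begin{prop}\label{est}
Put $\delta=\Lambda^{17}/K$. For each index $a$ and each $\xi$ with coordinates in $[-T,T]$ we have $|\partial_aW(\xi)|\le\delta$. A random variable $\widehat W_a(\xi)\in[-\delta,\delta]$ with $\E\widehat W_a(\xi)\approx\partial_aW(\xi)$ can be computed in $\Lambda^{O(1)}$ steps. The computation reads at most $\Lambda^6$ coordinates of $\xi$, and which ones it reads depends only on $a$ and its random input.
\end{prop}

\pf Let $a=(L,p)$. By (\ref{R}), Lemma \ref{cur} and summation by parts,
$$
\partial_aW\approx\sum_{b\bmod M}t_b,\qquad
t_b=R_h\big((\psi_a-\psi_a(bK))\zeta_b\big)+\big(\psi_a(bK)-\psi_a(bK+K)\big)J_b .
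$$
Lemma \ref{wave}, with Cauchy's estimate when $L^*\ge2K$, gives
$$
|\psi_a(z)-\psi_a(bK)|\le C(K+|z-bK|)/L^*
$$
in the strip. So $t_b$ is a linear combination, with coefficients $O(K/L^*)$, of $O(\Lambda^2)$ quantities of the kind bounded in Proposition \ref{small}. Hence $|t_b|\le C\Lambda^{12}/L^*$.

By Lemma \ref{wave} and the Gaussian decay of $\zeta_b$, $t_b$ is negligible unless $d(bK,p)\le2\Lambda^4L^*$. The number $n_a$ of such $b$ is $O(\Lambda^4L^*/K)$. If $b$ is chosen uniformly among them, then
$$
\E\,n_at_b\approx\partial_aW,\qquad |n_at_b|\le C\Lambda^{16}/K .
$$

Estimate each of the $O(\Lambda^2)$ quantities in $t_b$ by the average of $\lceil K^5\rceil$ independent copies of the variable in Lemma \ref{loc}(a). By Hoeffding's inequality, with high probability all the errors are at most $2/K$. The resulting estimate of $n_at_b$ then lies in $[-\delta,\delta]$. Truncating it to this interval thus changes its mean negligibly, and defines $\widehat W_a$. Only values of $h$ within distance $O(m)$ of $bK$ are used, so the last claim follows from the remark after (\ref{hb}).
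\epf

\section{The algorithm}

\subsection{Sampling the field}

We use the heat bath chain for $\xi$, evaluated backwards in time. This device goes back to \cite{PW,FFG}, and was used for local sampling in \cite{FGWWY,LWY}. Each update is carried out by Poisson thinning, as in \cite{BPR}.

\begin{prop}\label{coarse}
There is a function $\tilde\xi$ of the random table, with coordinates in $[-T,T]$, whose law is close to that of $\xi$ under (\ref{joint}). Each coordinate is computed in $\Lambda^{O(1)}$ steps.
\end{prop}

\pf By Proposition \ref{mix}, it suffices to sample the law $\Pi$ of $\xi$ conditioned on $\max|\xi_a|\le T$. An \emph{update} of coordinate $a$ repeats the following trial until it succeeds.
\begin{enumerate}
\item Draw $t$ from the Gaussian law of mean $\delta$ and variance $1$, conditioned on $[-T,T]$.
\item Draw a Poisson process of rate $2\delta$ on $[-T,t]$.
\item At each of its points $s$, compute an independent $\widehat W_a$, with $\xi_a=s$ and the other coordinates at their current values. Reject with probability $(\delta-\widehat W_a)/2\delta$.
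\item If no point has rejected, set $\xi_a=t$.
\end{enumerate}
If $\widehat W_a$ were unbiased, $t$ would be accepted with probability
$$
\exp\Big(-\int_{-T}^t(\delta-\partial_aW)\,ds\Big)\ \propto\ e^{-\delta t+W|_{\xi_a=t}} .
$$
The new value would then have exactly its conditional law under $\Pi$. The bias is negligible, so the update is close to the exact one, uniformly in the current state.

A trial with no Poisson points always succeeds. Let $Q$ be the total number of points in the trials before the first such trial. Each trial has a Poisson number of points with mean at most $\nu=4\delta T\le4\Lambda^{-10}$. Summing a geometric series gives
$$
\E\,e^Q\le\frac1{1-(e^{e\nu}-1)}\le1+C\Lambda^{-10}.
$$
By Proposition \ref{est}, the result of the update is determined by at most $\Lambda^6Q$ of the other coordinates. Both $Q$ and this set of coordinates depend only on the random input of the update.

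Run $\Lambda^3$ sweeps, each updating all the coordinates in a fixed order with independent inputs. To find a coordinate of the final state, look at its last update. For each coordinate that this update may read, look at the most recent earlier update of that coordinate, and continue recursively.

Reveal the distinct updates so reached one at a time. Their values of $Q$ are independent. While the total of these values is below $\Lambda^2$, at most $\Lambda^8$ updates have been reached. The probability that the total ever reaches $\Lambda^2$ is therefore at most
$$
e^{-\Lambda^2}(1+C\Lambda^{-10})^{\Lambda^8},
$$
which is negligible. If this happens we return $0$. Otherwise the recursion takes $\Lambda^{O(1)}$ steps and has depth at most $\Lambda^2$. Each level goes back at most one sweep, so the initial state is never consulted.

This defines $\tilde\xi$. With high probability it equals the final state of the chain, whatever the initial state. Taking the initial state to have law $\Pi$, the final state has law close to $\Pi$, since there are at most $N\Lambda^3$ updates.
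\epf

\subsection{The eigenvalues}

\begin{thm}\label{main}
There is an absolute constant $\alpha$ with the following property. For every $\beta>0$ there is an algorithm which, given $N$, $\varepsilon\in(0,\frac12)$, $j\in\{1,\dots,N\}$ and access to a table of independent uniform random numbers, returns $\tilde\theta_j\in[0,2\pi)$ after at most $C_\beta(\log(N/\varepsilon))^\alpha$ steps. The law of $(\tilde\theta_1,\dots,\tilde\theta_N)$ is within total variation distance $\varepsilon$ of the law of the angles $0\le\theta_1<\dots<\theta_N<2\pi$ of the circular $\beta$-ensemble. The number of the $\tilde\theta_j$ in any given arc can be computed at the same cost.
\end{thm}

\pf Suppose first that $N\ge\Lambda^{40}$. Take $\tilde\xi$ from Proposition \ref{coarse}. The corresponding $h=\omega\phi$ is admissible by (\ref{hb}). Take $\tilde u$ from Proposition \ref{fine}, using a separate part of the table. With $\sigma=e^{-5\Lambda}$ put
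$$
z_j=j+\tilde u_j+U+\sigma U_j,\qquad z_{j+N}=z_j+N,
$$
where $U$ is uniform on $[0,N)$ and $U_1,\dots,U_N$ are uniform on $[-1,1]$, all independent. Each $z_j$ costs $\Lambda^{O(1)}$ steps. Let $N\tilde\theta_j/2\pi$ be the $j$th smallest of the points $z_l$ in $[0,N)$.

We always have $|z_l-l-U|\le K+1$. So the number of points in $[0,y)$ is found by computing $z_l$ for the $O(K)$ labels nearest to $-U$ and to $y-U$. The $j$th point lies within $O(K)$ of $j$, and is found in the same way. This proves the claims about cost.

Couple $(\tilde\xi,\tilde u)$ with a sample $(\xi,u)$ of (\ref{joint}), so that with high probability $\tilde\xi=\xi$ and $\max|\tilde u_j-u_j|\approx0$. Because of the terms $\sigma U_j$, replacing $\tilde u$ by $u$ changes the conditional law of $(z_j)$ by at most $N\max|\tilde u_j-u_j|/\sigma$ in total variation. This is negligible. By Proposition \ref{mix}, the output is therefore close to a sample from (\ref{cbe}) in which each angle has been moved independently by at most $2\pi\sigma/N$.

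It remains to bound the effect of these moves. Under (\ref{cbe}), the p.d.f.\ of one angle given the others is proportional to $|q(e^{i\theta})|^\beta$, with $q$ a polynomial of degree $N-1$. By Bernstein's inequality $|q|$ exceeds half its maximum on an arc of length $1/N$, so this p.d.f.\ is at most $CN$. It is log-concave between consecutive zeros, so its variation is at most $CN^2$. Moving all $N$ angles thus changes the law by at most $CN^2\sigma\le Ce^{-3\Lambda}$. For $\Lambda_0$ large the total error is below $e^{-\Lambda}\le\varepsilon$.

If $N<\Lambda^{40}$ we generate the coefficients of (\ref{rec}) as in \cite{KN}. We find all the zeros of $\chi_N$ with negligible error, by bisection on the monotone Pr\"ufer phase. We then perturb and sort them as above. This takes $\Lambda^{O(1)}$ steps.
\epf

We remark that all answers refer to one sample. So $q$ eigenvalues, chosen adaptively if desired, cost $q$ times (\ref{cost}), and $N$ processors sharing the table produce the whole spectrum in time (\ref{cost}) without communicating.

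\subsection{The characteristic polynomial}

The polynomial $\tilde\chi_N(\lambda)=\prod_j(\lambda-e^{i\tilde\theta_j})$ involves every eigenvalue. However, the contribution of the distant ones can be read off from the field.

\begin{thm}\label{char}
Let $0<\tau<1$. There is an algorithm, using the same table as that of Theorem \ref{main}, which given $\theta$ returns a number $\mathcal L(\theta)$ after at most $C_\beta(\tau^{-1}\log(N/\varepsilon))^{O(1)}$ steps. With probability at least $1-\varepsilon$,
$$
\big|\,\mathcal L(\theta)-\log|\tilde\chi_N(e^{i\theta})|\,\big|\le\tau\qquad\hbox{for all }\theta\notin\{\tilde\theta_1,\dots,\tilde\theta_N\}.
$$
\end{thm}

\pf Put $K_1=K\Lambda^3/\tau^2$ and $K_2=K_1K/\tau$. If $N<\Lambda^{40}$ or $N\le4K_2$ we compute all the eigenvalues, so assume otherwise. Let $y=N\theta/2\pi$ and
$$
\ell(x)=\log|1-e^{2\pi i(x+iK_1)/N}|,\qquad \Delta(x)=\frac12\log\Big(1+\frac{\sinh^2(\pi K_1/N)}{\sin^2(\pi x/N)}\Big).
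$$
Then $\log|1-e^{2\pi ix/N}|-\ell(x)+\Delta(x)$ is constant, and the first two terms have mean zero. Hence
$$
\log|\tilde\chi_N(e^{i\theta})|=\sum_{j=1}^N\ell(y-z_j)-\Big(\sum_{j=1}^N\Delta(y-z_j)-\int_0^N\Delta(y-x)\,dx\Big).
$$

On $d(x,0)\ge K_2$ the supremum and the variation of $\Delta$ are $O(K_1^2/K_2^2)$. The number of $z_j$ in any arc differs from its length by $O(K)$. So restricting the bracket to distance $K_2$ from $y$ makes an error $O(\tau^2/K)$. What remains is computed to within $\tau/10$ in $(\Lambda/\tau)^{O(1)}$ steps.

For the first sum we use the coupling in the proof of Theorem \ref{main}. With high probability, replacing $z_j$ by $x_j+U$ makes an error $O(N\sigma)$. By (\ref{eta}) the sum then equals $(\mu\eta)(y-U)$, where $\mu(k)=i\pi\,{\rm sgn}(k)e^{-K_1|k|}$. The algorithm uses $(\mu\phi)(y-U)$ in its place, which by Lemma \ref{wave} costs $\Lambda^{O(1)}$ steps.

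By (\ref{post}), given $u$ the field $\phi$ is Gaussian with mean $(1-A/\kappa\omega)\eta$ and covariance $\tilde S/(1+\kappa\omega\tilde S)\le K/\kappa$. So at each point $\mu(\eta-\phi)$ has conditional variance at most $CK/K_1=C\tau^2/\Lambda^3$. By (\ref{Ak}), its conditional mean differs negligibly from the multiplier $i\pi ke^{-K_1|k|}/\omega(k)$ applied to $\eta$. Now $1/\omega$ is convolution with the positive kernel $\pi^{-1}\log\coth(\pi|x|/4K)$ of mass $K$. The kernels of $ke^{-K_1|k|}$ and $|k|e^{-K_1|k|}$ are derivatives of the Poisson kernel, and have $L^1$ norm $O(1/K_1)$. When $\sup|\eta|\le3\Lambda^2$, the mean is thus $O(\tau^2/\Lambda)$.

It follows that with high probability $|\mu(\eta-\phi)|\le\tau/4$ at all integers. By (\ref{hb}) its derivative is $O(\Lambda^4/K_1)$, so the bound $\tau/2$ holds everywhere. Adding the errors completes the proof.
\epf

We remark that the translation invariance of (\ref{cbe}) was used throughout. Ensembles with edges, such as the Gaussian and Jacobi $\beta$-ensembles, are not covered. Nor have we shown that the error $\varepsilon$ can be removed at polylogarithmic expected cost.

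\begin{thebibliography}{99}\small
\bibitem{AJ} K.~Anand and M.~Jerrum, Perfect sampling in infinite spin systems via strong spatial mixing, {\it SIAM J. Comput.} {\bf 51} (2022).
\bibitem{BB} R.~Bauerschmidt and T.~Bodineau, A very simple proof of the LSI for high temperature spin systems, {\it J. Funct. Anal.} {\bf 276} (2019).
\bibitem{BPR} A.~Beskos, O.~Papaspiliopoulos and G.O.~Roberts, Retrospective exact simulation of diffusion sample paths with applications, {\it Bernoulli} {\bf 12} (2006).
\bibitem{BRY} A.S.~Biswas, R.~Rubinfeld and A.~Yodpinyanee, Local access to huge random objects through partial sampling, arXiv:1711.10692.
\bibitem{BL} H.J.~Brascamp and E.H.~Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, {\it J. Funct. Anal.} {\bf 22} (1976).
\bibitem{CR} E.S.~Coakley and V.~Rokhlin, A fast divide-and-conquer algorithm for computing the spectra of real symmetric tridiagonal matrices, {\it Appl. Comput. Harmon. Anal.} {\bf 34} (2013).
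\bibitem{DH} L.~Devroye and J.~Hamdan, A note on the exact simulation of a random eigenvalue of a GUE matrix, arXiv:2304.03741.
\bibitem{DE} I.~Dumitriu and A.~Edelman, Matrix models for beta ensembles, {\it J. Math. Phys.} {\bf 43} (2002).
\bibitem{ESY} L.~Erd\H os, B.~Schlein and H.-T.~Yau, Universality of random matrices and local relaxation flow, {\it Invent. Math.} {\bf 185} (2011).
\bibitem{FaR} M.~Fasi and L.~Robol, Sampling the eigenvalues of random orthogonal and unitary matrices, arXiv:2009.11515.
\bibitem{FGWWY} W.~Feng, H.~Guo, C.~Wang, J.~Wang and Y.~Yin, Towards derandomising Markov chain Monte Carlo, arXiv:2211.03487.
\bibitem{FFG} P.A.~Ferrari, R.~Fern\'andez and N.L.~Garcia, Perfect simulation for interacting point processes, loss networks and Ising models, {\it Stochastic Process. Appl.} {\bf 102} (2002).
\bibitem{Fo} P.J.~Forrester, {\it Log-gases and random matrices}, Princeton University Press, 2010.
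\bibitem{FR} P.J.~Forrester and E.M.~Rains, Jacobians and rank 1 perturbations relating to unitary Hessenberg matrices, {\it Int. Math. Res. Not.} (2006).
\bibitem{GBV} G.~Gautier, R.~Bardenet and M.~Valko, Fast sampling from $\beta$-ensembles, arXiv:2003.02344.
\bibitem{GGN} O.~Goldreich, S.~Goldwasser and A.~Nussboim, On the implementation of huge random objects, {\it SIAM J. Comput.} {\bf 39} (2010).
\bibitem{HKPV} J.B.~Hough, M.~Krishnapur, Y.~Peres and B.~Vir\'ag, Determinantal processes and independence, {\it Probab. Surv.} {\bf 3} (2006).
\bibitem{Jo} K.~Johansson, On fluctuations of eigenvalues of random Hermitian matrices, {\it Duke Math. J.} {\bf 91} (1998).
\bibitem{KR} S.~Karlin and Y.~Rinott, Classes of orderings of measures and related correlation inequalities I, {\it J. Multivariate Anal.} {\bf 10} (1980).
\bibitem{KN} R.~Killip and I.~Nenciu, Matrix models for circular ensembles, {\it Int. Math. Res. Not.} (2004).
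\bibitem{Le} M.~Ledoux, {\it The concentration of measure phenomenon}, American Mathematical Society, 2001.
\bibitem{LWY} H.~Liu, C.~Wang and Y.~Yin, Local Gibbs sampling beyond local uniformity, arXiv:2502.10795.
\bibitem{LV1} L.~Lov\'asz and S.~Vempala, Fast algorithms for logconcave functions: sampling, rounding, integration and optimization, {\it Proc. 47th FOCS} (2006).
\bibitem{LV2} L.~Lov\'asz and S.~Vempala, The geometry of logconcave functions and sampling algorithms, {\it Random Structures Algorithms} {\bf 30} (2007).
\bibitem{PW} J.G.~Propp and D.B.~Wilson, Exact sampling with coupled Markov chains and applications to statistical mechanics, {\it Random Structures Algorithms} {\bf 9} (1996).
\end{thebibliography}

\end{document}
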